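\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\newtheorem*{main}{Main Theorem}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}

\title[Polyhedral obstacle problems]{The vectorial obstacle problem
with an arbitrary polyhedral constraint}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 35R35; Secondary 35J88, 35B65}

\begin{document}

\begin{abstract}
We study minimisers of
$$\int_\Omega(|\nabla u|^2+2f\cdot u)\,dx,\qquad \Omega\subset\R^n,$$
among maps with values in an arbitrary convex polyhedron. Examples are
the multiple membrane problem and multi-phase field models on the Gibbs
simplex. For Lipschitz $f$ we prove that $u\in C^{1,1}$ and that
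$\Delta u$ has bounded variation. For non-degenerate forces, the free
boundary has locally finite $(n-1)$-dimensional measure, and up to a set
of dimension $n-2$ it is covered by countably many hypersurfaces with
H\"older continuous normals. Blow-ups are unique everywhere if $n=2$, and
outside a set of dimension $n-3$ if $n\ge3$.

The proofs rest on an inequality of epiperimetric type and on a Kato
inequality adapted to the polyhedron. They need neither a comparison
principle for the system nor a classification of its cones.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

Let
$$K=\{y\in\R^m:\ a_i\cdot y\le b_i,\ i=1,\dots,N\},\qquad |a_i|=1,$$
be a convex polyhedron with non-empty interior, possibly unbounded. Let
$N_K(y)$ be its outer normal cone at $y$. The subject of this paper is
the system
\begin{equation}\label{system}
u\in K,\qquad \Delta u=f+\nu,\qquad \nu\in N_K(u)
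\qquad\text{a.e. in }\Omega\subset\R^n .
\end{equation}
Its solutions are the local minimisers of
\begin{equation}\label{energy}
\int_\Omega(|\nabla u|^2+2f\cdot u)
\end{equation}
among $K$-valued maps. With $w_i:=b_i-a_i\cdot u\ge0$, the free boundary
is
$$\Gamma:=\Omega\cap\bigcup_i\partial\{w_i>0\}.$$
It is the set where $u$ passes from one face of $K$ to another.

When $K$ is a half-line, \eqref{system} is the classical obstacle problem.
There the solution is $C^{1,1}$ (Frehse \cite{F}) and its Laplacian has
bounded variation (Brezis and Kinderlehrer \cite{BK}). For positive forces
the free boundary has finite Hausdorff measure and blow-ups are unique
(Caffarelli \cite{C1,C2}, Weiss \cite{W}). Vector-valued variational
inequalities also have a long history, see \cite{HW}. If the constraint
set has a smooth boundary, the distance to that boundary solves a scalar
obstacle problem; this case is treated in \cite{FKS}. At a corner there
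is no such reduction, since several free boundaries meet and act on each
other.

The best known problem with corners is that of $m$ membranes, for which
$K=\{y_1\ge\dots\ge y_m\}$. Chipot and Vergara Caffarelli \cite{CV} proved
$W^{2,p}$ regularity in 1985, and the $C^{1,1}$ bound was found by Savin
and Yu \cite{SY1}. For constant forces, Savin and Yu went on to analyse
the intersections of the free boundaries of three membranes \cite{SY2}.
They also proved uniqueness of blow-ups, and $C^{1,\log}$ regularity near
regular intersections, for any number of membranes in the plane
\cite{SY3}. These are the closest earlier results. For $m\ge4$ and
$n\ge3$, the best general bound on the size of the free boundary that we
know of is porosity, due to Lindgren and Razani \cite{LR}; see the
discussion in \cite{SY1,SY2}. A second important constraint is the Gibbs
simplex, which appears in multi-phase field models with obstacle potential
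\cite{GNS}.

The question we answer is whether the four classical results above extend
to all polyhedra. The membrane problem has a comparison principle, but a
general polyhedron does not. Moreover, $\Delta w_i$ may take both signs
in $\{w_i>0\}$, and the homogeneous solutions are not classified.

For a different vectorial extension of the obstacle problem, the system
$\Delta u=u/|u|$, Andersson, Shahgholian, Uraltseva and Weiss \cite{ASUW}
proved an epiperimetric inequality at half-space solutions, and Du, Tang
and Wang \cite{DTW} proved optimal regularity.

\subsection{Main result and plan of the paper}

For a non-empty face $F$ of $K$, let $I(F)$ be the set of those $i$ with
$a_i\cdot y=b_i$ on $F$. Let $N_F$ be the convex cone, and $V_F$ the
linear space, generated by $\{a_i:i\in I(F)\}$. We write $P_F$ for the
orthogonal projection onto $V_F$, and $\partial N_F$ for the boundary of
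$N_F$ in $V_F$. The force is called \emph{non-degenerate} if
\begin{equation}\label{nd}
-P_Ff(x)\notin\partial N_F\qquad\text{whenever }u(x)\in F .
\end{equation}
This holds as soon as $f$ avoids a finite union of hyperplanes determined
by $K$. For a half-line it says that $f\neq0$ on the contact set.

\begin{main}
Let $n\ge2$, let $f$ be locally Lipschitz, and let $u$ solve
\eqref{system}.

{\rm 1.} We have $u\in C^{1,1}_{\rm loc}(\Omega)$ and
$\Delta u\in BV_{\rm loc}(\Omega)$.

\noindent Assume in addition \eqref{nd}.

{\rm 2.} The set $\Gamma$ has locally finite $(n-1)$-dimensional upper
Minkowski content, and hence locally finite $\mathcal H^{n-1}$-measure.

{\rm 3.} The limit
$$h_x(y)=\lim_{r\to0}\frac{u(x+ry)-u(x)-r\nabla u(x)y}{r^2}$$
exists locally uniformly for every $x\in\Gamma$ if $n=2$. If $n\ge3$ it
exists outside a set of Hausdorff dimension at most $n-3$.

{\rm 4.} There is a set $\Sigma$ of Hausdorff dimension at most $n-2$ such
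that for $x\in\Gamma\setminus\Sigma$ the convergence has rate
$O(r^{\alpha})$ for some $\alpha=\alpha(x)>0$, and
$$h_x(y)=q(y)+(y\cdot\omega)_+^2\,k_++(y\cdot\omega)_-^2\,k_- .$$
Here $|\omega|=1$, the vectors $k_\pm\in V_F$ are not both zero, $q$ is a
quadratic polynomial with values in $V_F^\perp$, and $F$ is the smallest
face containing $u(x)$. The set $\Gamma\setminus\Sigma$ is covered by
countably many hypersurfaces, each of class $C^{1,\beta}$ for some
$\beta>0$.
\end{main}

Condition \eqref{nd} holds for any number of membranes with strictly
ordered forces. It also holds for all equilibria of the symmetric
multi-phase obstacle model (Corollary \ref{examples}). It cannot be
dropped: every smooth $u\ge0$ solves the scalar problem with $f=\Delta u$,
so that $\Gamma$ could be any closed nowhere dense set. The scalar solution
$(x_1^2+x_2^2)/4$ shows that the bound on $\Sigma$ is sharp. We do not
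claim that $\Gamma$ is a manifold near the points in part 4. We also do
not know whether the exceptional set in part 3 can be non-empty.

Section \ref{s:epi} contains the central energy inequality (Theorem
\ref{epi}), and Section \ref{s:tools} a non-degeneracy property. Parts 1
and 2 follow from Theorems \ref{c11}, \ref{kato} and \ref{measure} in
Sections \ref{s:c11} and \ref{s:bv}. In Section \ref{s:mon} we combine
Theorem \ref{epi} with the monotonicity formula. Parts 3 and 4 follow from
Theorems \ref{decay} and \ref{structure} in Sections \ref{s:decay} and
\ref{s:structure}. Two finite-dimensional lemmas are proved in the
Appendix.

\subsection{Notation}

We write $B_r(x)$ for open balls, $B_r=B_r(0)$, and $\dim$ for Hausdorff
dimension. For a subspace $L\subset\R^n$, $\nabla_L$ is the gradient along
$L$. We put
$$Zv(y):=y\cdot\nabla v(y)-2v(y).$$
We fix a radial function $\phi\in C_c^\infty(B_1)$ with $\phi\ge0$ and
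$\int\phi=1$, and set $\phi_r=r^{-n}\phi(\cdot/r)$. Forces are always
locally bounded. Solutions then belong to $W^{2,s}_{\rm loc}$ for every
$s<\infty$, and $\nu$ is locally bounded (Lemma \ref{basic}). Sections
\ref{s:tools}--\ref{s:bv} are valid also for $n=1$, and they do not use
Section \ref{s:epi}.

\section{An inequality of epiperimetric type}\label{s:epi}

The epiperimetric inequalities of \cite{W,ASUW} bound the excess energy of
a solution by its deviation from homogeneity. Logarithmic versions, and
their relation to \L ojasiewicz inequalities, are developed in
\cite{CSV1,CSV2}. We allow one more term on the right-hand side, the
derivative along the directions in which the cone is constant. In return
the inequality holds at every cone of one or two variables, with no
information on the linearised problem. The extra term is dealt with in
Section \ref{s:decay}.

In this section $K$ is a cone, that is, all $b_i=0$. We fix $f_0\in\R^m$
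with $-P_Ff_0\notin\partial N_F$ for every face $F$, and put
$$M_{f_0}(v):=\int_{B_1}(|\nabla v|^2+2f_0\cdot v)
-2\int_{\partial B_1}|v|^2 .$$

\begin{thm}\label{epi}
Let $k\in\{1,2\}$ and let $L\subset\R^n$ be a subspace of dimension $n-k$.
Let $h$ be a $2$-homogeneous solution with force $f_0$ and $\nabla_Lh=0$.
There are $C,\delta>0$ and $p\in[1,2)$, with $p=1$ if $k=1$, such that the
following holds. If $u$ solves \eqref{system} in $B_3$,
$\sup_{B_3}|u-h|\le\delta$ and
$$\eps:=\sup_{B_3}\big(|Zu|+|\nabla_Lu|+|f-f_0|\big)\le1,$$
then
$$M_{f_0}(u)-M_{f_0}(h)\le C\eps^{2/p}.$$
\end{thm}

\begin{proof}
Write $x=(\rho\theta,x'')$ with $\rho\ge0$, $\theta\in\Sp^{k-1}$ and
$x''\in L$. On $\Sp^0=\{\pm1\}$ we use the counting measure, and
$\theta$-derivatives are zero. We denote the norm of $L^2(\Sp^{k-1})$ by
$\|\cdot\|$.

\smallskip\noindent
{\bf Step 1: A finite-dimensional reduction.}
The reduction is a constrained version of that in \cite{S1}. For $k=2$
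let $\Pi$ be the $L^2$-projection onto $\R^m$-valued trigonometric
polynomials of degree at most $2$. For $k=1$ let $\Pi$ be the identity.
In both cases
\begin{equation}\label{coercive}
\|\nabla_\theta v\|^2-2k\|v\|^2+5\|\Pi v\|^2\ge\|v\|^2 ,
\end{equation}
and the left-hand side is equivalent to the squared $W^{1,2}$-norm. For
$\xi$ in the range of $\Pi$ define
\begin{equation}\label{defg}
\begin{split}
\mathcal E(v)&:=\int_{\Sp^{k-1}}
(|\nabla_\theta v|^2-2k|v|^2+2f_0\cdot v),\\
g(\xi)&:=\min\{\mathcal E(v)+5\|\Pi v-\xi\|^2:\
v\in W^{1,2}(\Sp^{k-1};K)\}.
\end{split}
\end{equation}
The problem is uniformly convex. Its minimiser $v_\xi$ is therefore unique
and depends Lipschitz continuously on $\xi$ in $W^{1,2}$. Consequently
$g\in C^1$, with
$$\nabla g(\xi)=-2\eta_\xi,\qquad \eta_\xi:=5(\Pi v_\xi-\xi).$$
The minimiser is characterised by
\begin{equation}\label{link}
v\in K,\qquad \Delta_\theta v+2kv=f_0+5(\Pi v-\xi)+\nu_v,
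\qquad \nu_v\in N_K(v).
\end{equation}
For $k=2$ we have used Lemma \ref{basic} in dimension one, which also
gives $v_\xi\in C^{1,1}$.

Write $h=\rho^2v_0(\theta)$ and $\xi_0=\Pi v_0$. Then $v_0$ satisfies
\eqref{link} with $\xi=\xi_0$. Hence $v_{\xi_0}=v_0$, $\eta_{\xi_0}=0$
and $g(\xi_0)=\mathcal E(v_0)$. By Lemma \ref{loj} of the Appendix,
\begin{equation}\label{lojineq}
|g(\xi)-g(\xi_0)|^p\le C\|\eta_\xi\|^2
\qquad\text{for $\xi$ near $\xi_0$},
\end{equation}
with $p$ as in the statement.

\smallskip\noindent
{\bf Step 2: A homogeneous map at distance $C\eps$ from $u$.}
Let $c(\theta):=u(\theta,0)$. We integrate $\nabla_Lu$, and then
$\partial_\rho(\rho^{-2}u)=\rho^{-3}Zu$ on $\{x''=0\}$, to obtain
\begin{equation}\label{close}
|u-\rho^2c(\theta)|\le C\eps\qquad\text{in }B_3 .
\end{equation}
Put $\xi=\Pi c$, $v=v_\xi$, $\eta=\eta_\xi$ and $U=\rho^2v(\theta)$. Then
$U\in C^{1,1}$ solves \eqref{system} with force $f_0+\eta(\theta)$ and
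reaction $\nu_v(\theta)$. The difference $z=u-U$ satisfies
$\nu\cdot z\ge0$ and $\nu_v\cdot z\le0$. Thus
\begin{equation}\label{zdz}
z\cdot\Delta z\ge|\nu_v\cdot z|-\eta\cdot z-\eps|z| .
\end{equation}
With $\psi=z/\rho^2$ and $t=\log\rho$ we have
$$\Delta z=\Delta_\theta\psi+2k\psi+\psi_{tt}+(k+2)\psi_t
+\rho^2\Delta_{x''}\psi .$$
In the region $\frac12<\rho<2$, $|x''|<1$, the quantities $\psi_t$,
$\nabla_{x''}\psi$ and $\psi-(c-v)$ are bounded by $C\eps$. Let
$\chi(t,x'')\ge0$ be smooth and compactly supported in this region, with
integral one. Multiply \eqref{zdz} by $\chi/\rho^2$ and integrate by parts
with respect to $d\theta\,dt\,dx''$. Dropping terms of the right sign, we
get
$$\int\chi\,\big(|\nabla_\theta\psi|^2-2k|\psi|^2-\eta\cdot\psi\big)
\le C\eps(\|c-v\|+\eps).$$
Now $-\eta=5\Pi(c-v)=5\Pi\psi+O(\eps)$. So \eqref{coercive} gives
$\|c-v\|^2\le C\eps(\|c-v\|+\eps)$, that is, $\|c-v\|\le C\eps$. Together
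with \eqref{close} this yields
\begin{equation}\label{small}
\sup|\eta|+\|z\|_{L^2(B_2)}\le C\eps .
\end{equation}

\smallskip\noindent
{\bf Step 3: Comparison of the energies.}
Test $\frac12\Delta|z|^2=|\nabla z|^2+z\cdot\Delta z$ with a cut-off
function supported in $B_2$. By \eqref{zdz} and \eqref{small},
$$\int_{B_1}\big(|\nabla z|^2+|\nu_v\cdot z|\big)\le C\eps^2 .$$
Since $U$ is $2$-homogeneous, an integration by parts gives
$$M_{f_0}(u)-M_{f_0}(U)=\int_{B_1}\big(|\nabla z|^2
-2(\eta+\nu_v)\cdot z\big)-2\int_{\partial B_1}|z|^2\le C\eps^2 .$$
For the same reason
$$M_{f_0}(U)=\int_{B_1}U\cdot(2f_0-\Delta U)=\kappa\,\mathcal E(v)
\le\kappa\,g(\xi)$$
with $\kappa=\kappa(n,k)>0$, and $M_{f_0}(h)=\kappa\,g(\xi_0)$. If $\delta$
is small then $\xi$ is near $\xi_0$. Hence \eqref{lojineq} and
\eqref{small} give $g(\xi)-g(\xi_0)\le C\eps^{2/p}$, which finishes the
proof.
\end{proof}

\section{The equation and non-degeneracy}\label{s:tools}

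The following facts are standard.

\begin{lem}\label{basic}
Let $|f|\le A$ and let $u$ be a local minimiser of \eqref{energy}. Then
$u\in W^{2,s}_{\rm loc}$ for all $s<\infty$, and \eqref{system} holds with
$|\nu|\le A$. If $\tilde u$ is a solution with force $\tilde f$, then
\begin{equation}\label{sub}
\Delta|u-\tilde u|\ge-|f-\tilde f|
\quad\text{in the sense of distributions.}
\end{equation}
\end{lem}

\begin{proof}
In a ball $B\Subset\Omega$, let $u_\eps$ minimise
$\int_B(|\nabla v|^2+2f\cdot v+\eps^{-1}\dist^2(v,K))$ with the boundary
values of $u$. Then $\Delta u_\eps=f+\nu_\eps$, where
$\eps\nu_\eps=u_\eps-\pi_K(u_\eps)$ and $\pi_K$ is the nearest point
projection. The convex function $G=\frac12(\dist(\cdot,K)-\eps A)_+^2$ has
a Lipschitz gradient. Testing the equation with $\nabla G(u_\eps)$ gives
$\int_B(|\nu_\eps|-A)_+^2\le0$. By lower semicontinuity and uniqueness of
the minimiser, $u_\eps\to u$. The convergence is weak in
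$W^{2,s}_{\rm loc}$ and locally uniform. The inequalities
$\nu_\eps\cdot(y-u_\eps)\le0$, $y\in K$, pass to the limit and give
\eqref{system}. Finally, \eqref{sub} follows from
$(\nu-\tilde\nu)\cdot(u-\tilde u)\ge0$.
\end{proof}

Conversely, solutions of \eqref{system} are local minimisers by convexity.
The limiting argument above also shows that solutions are stable under
locally uniform convergence of $u$ and $f$.

If $f$ is continuous and \eqref{nd} holds, then on each compact subset of
$\Omega$ there is $\delta>0$ such that, for every face $F$,
\begin{equation}\label{ndq}
\dist(u(x),F)\le\delta\quad\Longrightarrow\quad
\dist(-P_Ff(x),\partial N_F)\ge\delta .
\end{equation}
We now show that near each free boundary point at least one $w_i$ grows
quadratically.

\begin{prop}[Non-degeneracy]\label{ndeg}
Assume \eqref{ndq} in $B_r(x_0)$, where $x_0\in\Gamma$ and $r\le r_0$.
Then there is an index $i$ such that $w_i$ has a zero in $B_r(x_0)$ and
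$\sup_{B_r(x_0)}w_i>cr^2$. The constants $c,r_0>0$ depend only on $n$, $K$,
$\delta$ and the Lipschitz constant of $f$.
\end{prop}

\begin{proof}
Take $x_0=0$. Let $I$ be the set of those $i$ for which $w_i$ has a zero
in $B_r$, and suppose that $w_i\le cr^2$ in $B_r$ for all $i\in I$. The
affine function $\ell(y)=\sum_{i\in I}(b_i-a_i\cdot y)$ attains its minimum
on $K$. There are only finitely many sets $I$, so for small $r_0$ this
minimum is zero. Thus $F=K\cap\{\ell=0\}$ is a non-empty face. Hoffman's
bound \cite{H} states that $\dist(\cdot,F)\le C\ell$ on $K$.

Fix $y_0\in F$ and put $v=P_F(u-y_0)$. In $B_r$ we have
$$|v|\le\dist(u,F)\le Ccr^2,\qquad \Delta v=P_Ff+\nu,\qquad \nu\in N_F .$$
Testing the equation with $\phi_r$ gives
$\dist(-P_Ff(x),N_F)\le C(c+r)<\delta$ for all $x\in B_r$, provided $c$
and $r_0$ are small. By \eqref{ndq}, the ball of radius $\delta$ in $V_F$
around $-P_Ff(x)$ then lies in $N_F$. Every $\xi\in N_F$ satisfies
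$\xi\cdot v\le0$, and therefore $f\cdot v\ge\delta|v|$. Also
$\nu\cdot v=\nu\cdot(u-y_0)\ge0$. Hence
$$\Delta|v|\ge\delta\qquad\text{in }B_r\cap\{v\ne0\}.$$
As in \cite[Proposition 1]{ASUW}, we apply the maximum principle to
$|v|-\frac{\delta}{2n}|\cdot-x|^2$. It shows that
$\sup_{B_r}|v|\ge\delta r^2/(8n)$ if $v(x)\ne0$ for some $x\in B_{r/2}$.
For small $c$ we conclude that $v=0$ in $B_{r/2}$. In that ball $w_i=0$ for
$i\in I$ and $w_i>0$ for $i\notin I$. This contradicts $0\in\Gamma$.
\end{proof}

\section{A bound for the second derivatives}\label{s:c11}

We follow the quadratic part of $u$ through the scales, a device used in
\cite{ALS}. As for membranes \cite{SY1}, the set of relevant constraints
changes only a bounded number of times.

\begin{thm}\label{c11}
If $u$ solves \eqref{system} in $B_1$ and $0<\alpha\le1$, then
$$\|D^2u\|_{L^\infty(B_{1/2})}\le C(n,\alpha,K)
\big(\|u\|_{L^2(B_1)}+\|f\|_{C^{0,\alpha}(B_1)}\big).$$
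\end{thm}

\begin{proof}
Denote the last bracket by $A$. Fix $x_0\in B_{1/2}$ and indices $j,l$.
For $r\le1/8$ put
\begin{align*}
H(r)&:=\int\phi_r(y)\,\partial_{jl}u(x_0+y)\,dy\in\R^m,\\
V(r)&:=\operatorname{span}\{a_i:\ w_i\text{ has a zero in }B_r(x_0)\}.
\end{align*}
Suppose that $w_i(x_1)=0$ with $x_1\in B_r(x_0)$. As $w_i\ge0$ and
$|\Delta w_i|\le2A$, the mean value inequality gives
$\int_{B_{2r}(x_1)}w_i\le CAr^{n+2}$. Moving the derivatives onto $\phi_r$,
we find $|a_i\cdot H(r)|\le CA$. Only finitely many sets of normals occur.
Hence the component of $H(r)$ in $V(r)$ is bounded by $CA$.

To control the other component, let $\Psi\in C_c^\infty(B_1)$ be the radial
function with $\nabla\Psi(y)=-y\phi(y)$. Then
$r\partial_r\phi_r=r^{-n}(\Delta\Psi)(\cdot/r)$, and integration by parts
gives
$$rH'(r)=\int\partial_{jl}\Psi(y)\,(f+\nu)(x_0+ry)\,dy .$$
We have $\int\partial_{jl}\Psi=0$, and $\nu\in V(r)$ a.e. in $B_r(x_0)$.
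So the component of $H'(r)$ orthogonal to $V(r)$ is bounded by
$CAr^{\alpha-1}$.

It follows that $H$ oscillates by at most $CA$ on any interval on which
$V(r)$ is constant. The spaces $V(r)$ increase with $r$, so $(0,1/8]$ is a
union of at most $m+1$ such intervals. Since $H$ is continuous and
$|H(1/8)|\le CA$, we obtain $|H|\le CA$. Finally,
$H(r)\to\partial_{jl}u(x_0)$ as $r\to0$ for a.e. $x_0$.
\end{proof}

\section{A Kato inequality and the measure of the free boundary}
\label{s:bv}

For scalar problems, $L^1$ estimates of the Laplacian come from Kato's
inequality for $|u-\tilde u|$. For systems the Euclidean norm gives
\eqref{sub}, which does not control the reaction. We replace it by a
seminorm built from $K$.

Let $\mathcal L$ be the family of all intersections of the hyperplanes
$a_i^\perp$, including $\R^m$ itself. Let $\pi_L$ be the orthogonal
projection onto $L\in\mathcal L$. Define
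$$\Phi(y):=\sup\Big\{\sum_{j=1}^l|y_j-y_{j-1}|:\ l\ge1,\ y_0=y,\
y_j=\pi_{L_j}y_{j-1},\ L_j\in\mathcal L\Big\}.$$
By Lemma \ref{length} of the Appendix, $\Phi(y)\le C_0|y|$. Being a
supremum of seminorms, $\Phi$ is a seminorm. By its definition,
\begin{equation}\label{para}
\Phi(y)\ge|y-\pi_Ly|+\Phi(\pi_Ly)\qquad\text{for }L\in\mathcal L .
\end{equation}
Inequalities of this form are known from the theory of paracontracting
matrices \cite{BE}.

\begin{thm}\label{kato}
Let $u,\tilde u$ solve \eqref{system} with forces $f,\tilde f$. Then, in
the sense of distributions,
\begin{equation}\label{katoineq}
\Delta\Phi(u-\tilde u)\ge|\Delta u-\Delta\tilde u|-(C_0+1)|f-\tilde f| .
\end{equation}
In particular, if $f$ is Lipschitz in $B_1$, then the total variation of
$\Delta u$ in $B_{1/2}$ is at most
$C(n,K)(\|u\|_{L^2(B_1)}+\|f\|_{C^{0,1}(B_1)})$.
\end{thm}

\begin{proof}
Let $v=u-\tilde u$. At almost every point we can write
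$\nu=\sum\lambda_ia_i$ with $\lambda_i\ge0$ and $\lambda_iw_i=0$, and
likewise for $\tilde\nu$. With $\mu_i=\lambda_i-\tilde\lambda_i$,
\begin{equation}\label{sign}
\mu_i\,(a_i\cdot v)=\lambda_i\tilde w_i+\tilde\lambda_iw_i\ge0 .
\end{equation}
At such a point let $J=\{i:a_i\cdot v=0\}$ and
$L=\bigcap_{i\in J}a_i^\perp$. Since $a_i\cdot\Delta v=0$ a.e. on
$\{a_i\cdot v=0\}$, we may assume that $\Delta v\in L$. Thus
\begin{equation}\label{proj}
\Delta v=\pi_L\Big(f-\tilde f+\sum_{i\notin J}\mu_ia_i\Big).
\end{equation}
Let $\xi$ be a subgradient of $\Phi$ at $v$. This means that
$\xi\cdot y\le\Phi(y)$ for all $y$, with equality at $y=v$. By
\eqref{para} and $\pi_Lv=v$, the vector $\xi'=\pi_L\xi$ is also a
subgradient at $v$. Applying \eqref{para} to the hyperplane $a_i^\perp$,
we get
$$(a_i\cdot v)(a_i\cdot\xi')=\xi'\cdot(v-\pi_{a_i^\perp}v)
\ge\Phi(v)-\Phi(\pi_{a_i^\perp}v)\ge|a_i\cdot v| .$$
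Together with \eqref{sign} this gives $\mu_i\,a_i\cdot\xi'\ge|\mu_i|$ for
$i\notin J$. Using \eqref{proj} twice, we obtain
$$\xi\cdot\Delta v\ge\sum_{i\notin J}|\mu_i|-C_0|f-\tilde f|
\ge|\Delta v|-(C_0+1)|f-\tilde f| .$$

The mollifications $\Phi_\eps$ of $\Phi$ are convex, so
$\Delta\Phi_\eps(v)\ge\nabla\Phi_\eps(v)\cdot\Delta v$. Their gradients are
bounded by $C_0$, and every cluster point of $\nabla\Phi_\eps(y)$ is a
subgradient of $\Phi$ at $y$. Fatou's lemma now gives \eqref{katoineq}.
For the last assertion take $\tilde u=u(\cdot+\sigma)$, test with a cut-off
function, divide by $|\sigma|$ and let $\sigma\to0$.
\end{proof}

We can now adapt the truncation argument of Caffarelli \cite{C1}.

\begin{thm}\label{measure}
Let $n\ge1$. Let $u$ solve \eqref{system} in $B_1$, and assume \eqref{ndq}
in $B_1$ and $\|u\|_{L^2(B_1)}+\|f\|_{C^{0,1}(B_1)}\le A$. For $r\le r_1$,
any family of disjoint balls of radius $r$ centred on $\Gamma\cap B_{1/4}$
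has at most $Cr^{1-n}$ members. The constants $C,r_1>0$ depend only on
$n,K,\delta,A$. In particular, if $n=1$ then $\Gamma\cap B_{1/4}$ has at
most $C$ points.
\end{thm}

\begin{proof}
By Theorems \ref{c11} and \ref{kato}, $z=\partial_jw_i$ is Lipschitz in
$B_{1/2}$ and $\Delta z$ is a measure of bounded mass there. Test this
measure with $\zeta\max(-s,\min(z,s))$, where $\zeta$ is a cut-off
function. Summing over $j$, we obtain
\begin{equation}\label{strip}
\int_{B_{3/8}\cap\{|\nabla w_i|<s\}}|D^2w_i|^2\le Cs
\qquad\text{for all }s>0 .
\end{equation}
Let $B$ be one of the balls, and let $i$ be the index given by Proposition
\ref{ndeg}. The Lipschitz map $\nabla w_i$ vanishes at a point of $B$, so
$|\nabla w_i|<Cr$ in $B$. At another point of $B$ it has length at least
$cr/2$. Hence each of the inequalities $|\nabla w_i|\le cr/6$ and
$|\nabla w_i|\ge cr/3$ holds on a fixed fraction of $B$. Poincar\'e's
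inequality gives $\int_B|D^2w_i|^2\ge c'r^n$. It remains to sum over the
balls and to use \eqref{strip} with $s=Cr$.
\end{proof}

\section{The monotonicity formula at several points}\label{s:mon}

We first reduce to the vertex of a cone. Fix a face $F\ne K$ and a point
$y_0\in F$. Let $\Gamma_F$ be the set of those $x\in\Gamma$ for which $F$
is the smallest face containing $u(x)$. These finitely many sets cover
$\Gamma$. In the open neighbourhood $\{w_i>0\text{ for }i\notin I(F)\}$ of
$\Gamma_F$ we have $\nu\in V_F$. There $u-P_Fu$ has a Lipschitz Laplacian
and is of class $C^{2,\alpha}$. This component accounts for the polynomial
$q$ in the Main Theorem.

The remaining component $P_F(u-y_0)$ solves \eqref{system} with force
$P_Ff$ for the cone
$$\{y\in V_F:\ a_i\cdot y\le0,\ i\in I(F)\}.$$
The faces of this cone correspond to the faces of $K$ that contain $F$,
and they have the same normal cones.

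\emph{For the rest of the proof of the Main Theorem we therefore assume
that $K$ is a cone whose normals $a_i$ span $\R^m$. We study the part $S$
of $\Gamma\cap\{u=0\}$ that lies in a fixed compact subset of $\Omega$.}

For $x\in S$ we have $\nabla u(x)=0$, because each $w_i$ has a minimum at
$x$. The vector $f(x)$ satisfies the hypothesis of Section \ref{s:epi}.
Put
$$u_{x,r}(y):=r^{-2}u(x+ry),\qquad W(x,r):=M_{f(x)}(u_{x,r}).$$
By Theorem \ref{c11} the maps $u_{x,r}$ are bounded in $C^{1,1}$ on compact
sets. Their subsequential limits as $r\to0$ are the \emph{blow-ups} at $x$.
They are solutions with force $f(x)$, and they are non-zero by Proposition
\ref{ndeg}.

We call $x_0,\dots,x_d$ \emph{$(\lambda,r)$-independent} if their mutual
distances are at most $r$, and each $x_j$ with $j\ge1$ has distance at
least $\lambda r$ from the affine hull of its predecessors. A set of
diameter at most $r$ that contains no such points lies within distance
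$\lambda r$ of a $(d-1)$-dimensional plane. For $d=0$ it is empty.

Part 1 of the next lemma is Weiss' formula \cite{W}; compare
\cite[Lemma 1]{ASUW}. The use of a monotonicity formula at independent
points, as in part 2, comes from \cite{S2,NV}.

\begin{lem}\label{mon}
{\rm 1.} The limit $W(x,0+)$ exists. There is a constant $C_1$ such that
$$e(x,r):=W(x,r)-W(x,0+)+C_1r$$
satisfies, for $x\in S$ and small $r$,
\begin{equation}\label{weiss}
\partial_re(x,r)\ge1+\frac2r\int_{\partial B_1}|Zu_{x,r}|^2 .
\end{equation}
Every blow-up $h$ at $x$ is $2$-homogeneous, and $M_{f(x)}(h)=W(x,0+)$.

{\rm 2.} Let $x_0,\dots,x_d\in S$ be $(\lambda,r)$-independent, and let $L$
be spanned by the vectors $x_j-x_0$. Then
\begin{equation}\label{span}
r+\sup_{B_3}\big(|Zu_{x_0,r}|+|\nabla_Lu_{x_0,r}|\big)^2
\le C_\lambda\max_{0\le j\le d}\big(e(x_j,6r)-e(x_j,r)\big).
\end{equation}
\end{lem}

\begin{proof}
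1. Since $r\partial_ru_{x,r}=Zu_{x,r}$,
$$\partial_rW=\frac2r\int_{B_1}(f(x)-\Delta u_{x,r})\cdot Zu_{x,r}
+\frac2r\int_{\partial B_1}|Zu_{x,r}|^2 .$$
We have $\nu\cdot u=0$ because $K$ is a cone. We also have
$\nu\cdot\partial_ju=0$ a.e., because $\nu(x')\cdot u$ is maximal at $x'$.
So the reaction does not contribute to the first integral. As $f$ is
Lipschitz, the first term is bounded, and \eqref{weiss} follows. Since $W$
is bounded, $W(x,0+)$ exists. Integrating \eqref{weiss} shows that $Zh=0$
for every blow-up $h$.

2. Apply \eqref{sub} to $u_{x,r}$ and $u_{x,(1+t)r}$, divide by $t$ and let
$t\to0$. This gives $\Delta|Zu_{x,r}|\ge-Cr$ in $B_6$. With \eqref{weiss}
we get
$$r+\sup_{B_4}|Zu_{x,r}|^2\le Cr+C\int_{B_6\setminus B_5}|Zu_{x,r}|^2
\le C\big(e(x,6r)-e(x,r)\big).$$
For $\sigma_j=(x_j-x_0)/r$ we have the identity
$$\sigma_j\cdot\nabla u_{x_0,r}(y)
=Zu_{x_0,r}(y)-Zu_{x_j,r}(y-\sigma_j).$$
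Every unit vector of $L$ is a combination of the $\sigma_j$ with
coefficients bounded in terms of $\lambda$. This proves \eqref{span}.
\end{proof}

\begin{lem}\label{point}
Let $x\in S$ and $k\in\{1,2\}$. There are $C,r_0>0$ and $p\in[1,2)$
depending on $x$, with $p=1$ if $k=1$, such that
\begin{equation}\label{pointineq}
e(x,r)^p\le C\Big(r+\sup_{B_3}
\big(|Zu_{x,r}|+|\nabla_Lu_{x,r}|\big)^2\Big)
\end{equation}
for all $r\le r_0$ and all subspaces $L$ of dimension $n-k$.
\end{lem}

\begin{proof}
Otherwise there are $r_j\to0$ and $L_j$ for which \eqref{pointineq} fails
with $C=j$ and exponent $p_j$. Here $p_j=1$ if $k=1$, and $p_j=2-1/j$ if
$k=2$. The suprema then tend to zero. Along a subsequence $L_j\to L$ and
$u_{x,r_j}\to h$, where $h$ is a blow-up with $\nabla_Lh=0$. Choose
rotations $R_j\to{\rm Id}$ with $R_jL=L_j$. For large $j$, Theorem
\ref{epi} applies to $u_{x,r_j}\circ R_j$. It yields \eqref{pointineq} for
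$r_j$ and $L_j$, with $C$ and $p$ independent of $j$. Since $e(x,r_j)\le1$
and $p_j\ge p$ for large $j$, this is a contradiction.
\end{proof}

\section{Decay of the energy and uniqueness of blow-ups}\label{s:decay}

Lemmas \ref{mon} and \ref{point} show that, at a given scale, the energy
drops by a definite amount except near a plane of dimension $n-k-1$. As
the energy is monotone, a drop at a small positive fraction of the scales
is enough for uniqueness. We count the two kinds of scales as in the
quantitative stratification of Cheeger and Naber \cite{CN}.

\begin{thm}[Energy decay]\label{decay}
For $k=1,2$ there is a set $\Sigma_k\subset S$ with
$\dim\Sigma_k\le n-k-1$, empty if $n=k$, with the following property. For
$x\in S\setminus\Sigma_k$ there are $C,\alpha>0$ such that, for small $r$,
\begin{equation}\label{rate}
e(x,r)\le C\vartheta(r)^2,\qquad\text{where}\quad
\vartheta(r)=\begin{cases}r^\alpha&\text{if }k=1,\\
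|\log r|^{-\frac12-\alpha}&\text{if }k=2.\end{cases}
\end{equation}
At such a point the blow-up $h_x$ is unique. The distance
$\sup_{B_1}|u_{x,r}-h_x|$ is $O(r^\alpha)$ if $k=1$, and
$O(|\log r|^{-\alpha})$ if $k=2$.
\end{thm}

\begin{proof}
Let $d=n-k$. Let $\Sigma_k$ be the set of points at which \eqref{rate}
holds for no choice of $C,\alpha>0$. The set $S$ is a countable union of
sets $S'$ on which Lemma \ref{point} holds with the same $C,r_0,p$, and on
which $e(\cdot,r_0)\le1$. We may assume that $\diam S'\le r_1:=r_0/6$, and
that $p>1$ if $k=2$. It suffices to estimate $\dim(\Sigma_k\cap S')$. Fix
$\lambda\in(0,1/6)$ and $\tau\in(0,1)$.

\smallskip\noindent
{\bf Step 1: One scale.}
There is $c\in(0,1/2)$ with the following property. Suppose that
$A\subset S'$, $\diam A\le r\le r_1$, and $e(\cdot,6r)\le E$ on $A$, where
$0<E\le1$. Then
$$A^*:=\{x\in A:\ e(x,r)>E-cE^p\}$$
contains no $(\lambda,r)$-independent points $x_0,\dots,x_d$. Indeed, at
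such points $e(x_j,6r)-e(x_j,r)\le cE^p$. By \eqref{pointineq} and
\eqref{span} we would get
$$(E/2)^p\le e(x_0,r)^p\le CC_\lambda cE^p,$$
which is false for small $c$.

Hence $A^*$ can be split into at most $C_n\lambda^{1-d}$ sets of diameter at
most $\lambda r$, and it is empty if $d=0$. We call these pieces
\emph{bad}. On them $e(\cdot,6\lambda r)\le E$. The set $A\setminus A^*$
can be split into at most $C_n\lambda^{-n}$ \emph{good} pieces of diameter
at most $\lambda r$. On them $e(\cdot,6\lambda r)\le E-cE^p$. The constant
$C_n$ depends only on $n$.

\smallskip\noindent
{\bf Step 2: Iteration.}
Start with $A=S'$, $r=r_1$, $E=1$, and apply Step 1 repeatedly to all
pieces. Define $E_0=1$ and $E_{l+1}=E_l-cE_l^p$. Then $E_l=(1-c)^l$ if
$p=1$, and $E_l\le Cl^{-1/(p-1)}$ if $p>1$. A piece of generation $j$ has
diameter at most $\lambda^jr_1$. If $l$ of the $j$ steps leading to it were
good, then $e(\cdot,6\lambda^jr_1)\le E_l$ on it.

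Suppose that for all large $j$ the piece of generation $j$ containing $x$
has $l\ge\tau j$. Then \eqref{rate} holds at $x$; for $k=2$ we use here
that $1/(p-1)>1$. If $d=0$ all steps are good, and so
$\Sigma_k=\emptyset$.

If $d\ge1$, the number of pieces of generation $j$ with $l<\tau j$ is at
most $(2C_n)^j\lambda^{(1-d-n\tau)j}$. Every point of $\Sigma_k\cap S'$
lies in such a piece for infinitely many $j$. Therefore
$$\dim(\Sigma_k\cap S')\le d-1+n\tau+\frac{\log(2C_n)}{|\log\lambda|}.$$
Now let $\lambda,\tau\to0$.

\smallskip\noindent
{\bf Step 3: Convergence.}
We argue as in \cite{W} and \cite[Theorem 3]{ASUW}. For $s<r$,
\eqref{weiss} and the Cauchy--Schwarz inequality give
$$\|u_{x,r}-u_{x,s}\|_{L^2(\partial B_1)}
\le\big(e(x,r)\log(r/s)\big)^{1/2}.$$
Sum this over the radii $r,r/2,r/4,\dots$ if $k=1$, and over
$r,r^2,r^4,\dots$ if $k=2$. We find that $u_{x,r}$ converges in
$L^2(\partial B_1)$ at the asserted rate. Blow-ups are homogeneous, so
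there is only one. By \eqref{sub}, $\Delta|u_{x,r}-h_x|\ge-Cr$ in $B_1$.
This gives the same rate uniformly in $B_{1/2}$, and by scaling in $B_1$.
\end{proof}

The case $k=2$ proves part 3 of the Main Theorem.

\section{Structure of the free boundary}\label{s:structure}

\begin{thm}\label{structure}
There is a set $\Sigma\supset\Sigma_1$ with $\dim\Sigma\le n-2$ such that
$$h_x(y)=(y\cdot\omega_x)_+^2k_++(y\cdot\omega_x)_-^2k_-,\qquad
|\omega_x|=1,\quad(k_+,k_-)\ne0,$$
for every $x\in S\setminus\Sigma$. The set $S\setminus\Sigma$ is covered by
countably many hypersurfaces, each of class $C^{1,\beta}$ for some
$\beta>0$.
\end{thm}

\begin{proof}
Let $X$ be the set of those $x\in S$ at which no blow-up is constant along
a hyperplane. By compactness, for each $x\in X$ there is $\gamma>0$ such
that $\sup_{B_3}|\nabla_Lu_{x,r}|\ge\gamma$ for all hyperplanes $L$ and all
small $r$. Fix $\lambda\in(0,1)$. Then $X$ is a countable union of sets
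$X'$ on which this holds with the same $\gamma$ for $r\le r_1$, and on
which $C_\lambda e(\cdot,6r_1)<\gamma^2$.

By \eqref{span}, $X'$ contains no $(\lambda,r)$-independent points
$x_0,\dots,x_{n-1}$ with $r\le r_1$. So every subset of $X'$ of diameter
at most $r\le r_1$ splits into at most $C_n\lambda^{2-n}$ sets of diameter
at most $\lambda r$. Iterating, we get
$\dim X\le n-2+\log C_n/|\log\lambda|$. Hence $\dim X\le n-2$.

Put $\Sigma=\Sigma_1\cup X$. For $x\in S\setminus\Sigma$ the blow-up is
non-zero, $2$-homogeneous and a function of one variable. It therefore has
the stated form.

By Theorem \ref{decay} and interpolation with the $C^{1,1}$ bound,
$S\setminus\Sigma$ is a countable union of sets $Y$ of the following kind.
There are $C,\beta,r_1>0$ such that $\diam Y\le r_1$ and
$$e(x,6r)^{1/2}+\|u_{x,r}-h_x\|_{C^1(B_3)}\le Cr^\beta,\qquad
|k_+|+|k_-|\ge1/C$$
for $x\in Y$ and $r\le r_1$. Moreover $\omega_x\cdot\omega_{x'}\ge1/2$ for
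$x,x'\in Y$.

Let $x,x'\in Y$ and $r=|x-x'|>0$. Let $\sigma$ be either $(x'-x)/r$ or a
unit vector orthogonal to $\omega_{x'}$. Then
$|\sigma\cdot\nabla u_{x,r}|\le Cr^\beta$ in $B_1$. In the first case this
follows from \eqref{span}, and in the second from the closeness of
$u_{x',r}$ to $h_{x'}$. The same bound then holds for
$\sigma\cdot\nabla h_x$, and so $|\sigma\cdot\omega_x|\le Cr^\beta$. We
have shown that
$$|\omega_x\cdot(x'-x)|\le C|x-x'|^{1+\beta},\qquad
|\omega_x-\omega_{x'}|\le C|x-x'|^\beta .$$
Whitney's extension theorem gives $G\in C^{1,\beta}(\R^n)$ with $G(x)=0$
and $\nabla G(x)=\omega_x$ for $x\in Y$. Thus $Y$ lies in the
$C^{1,\beta}$ hypersurface $\{G=0,\ \nabla G\ne0\}$.
\end{proof}

This completes the proof of the Main Theorem. We record two applications.

\begin{cor}\label{examples}
All conclusions of the Main Theorem hold in the following cases.

{\rm 1.} The membrane problem $K=\{y_1\ge\dots\ge y_m\}$, for any $m$, with
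locally Lipschitz forces $f_1>\dots>f_m$.

{\rm 2.} Every solution of the variational inequality associated with the
multi-phase energy $\int(|\nabla u|^2+1-|u|^2)$ on the simplex
$K=\{y_i\ge0,\ \sum y_i=1\}$, whether or not it is a minimiser.
\end{cor}

\begin{proof}
Let $e_1,\dots,e_m$ be the standard basis. In both cases we show that
$-P_Ff$ is a combination of all the generators of $N_F$ with positive
coefficients. Then it is interior to $N_F$ in $V_F$.

1. A face $F$ corresponds to a division of $\{1,\dots,m\}$ into blocks of
consecutive indices. Let $\bar f$ be the mean force in a block
$\{s,\dots,t\}$. This block contributes
$\sum_{j=s}^{t-1}\lambda_j(e_{j+1}-e_j)$ to $-P_Ff$, where
$\lambda_j=\sum_{i=s}^j(f_i-\bar f)>0$.

2. We work in the affine hull of the simplex, with origin at its barycentre
$o$. Then $u$ solves \eqref{system} with $f=o-u$, which is locally
Lipschitz by Lemma \ref{basic}. For $F=\{y\in K:y_i=0,\ i\in I\}$, the cone
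$N_F$ is generated by the vectors $o-e_i$, $i\in I$. If $u(x)\in F$, then
$-P_Ff(x)=(m-|I|)^{-1}\sum_{i\in I}(o-e_i)$.
\end{proof}

\section{Appendix}

It is known that orbits of finitely many orthogonal projections in $\R^m$
have bounded length; see G\"unt\"urk and Thao \cite{GT} for a stronger
result. We include a short proof.

\begin{lem}\label{length}
For every finite family $\mathcal L$ of subspaces of $\R^m$ there is $C_0$
such that, whenever $y_j=\pi_{L_j}y_{j-1}$ with $L_j\in\mathcal L$,
$$\sum_{j=1}^l|y_j-y_{j-1}|\le C_0\big(|y_0|^2-|y_l|^2\big)^{1/2}.$$
\end{lem}

\begin{proof}
We use induction on the number of subspaces. For one subspace the claim is
Pythagoras' theorem. The component of $y_j$ in $\bigcap\mathcal L$ is
constant, so we may assume that it vanishes. For such vectors
$|y|\le C'\max_{L\in\mathcal L}\dist(y,L)$.

Cut the sequence of steps into consecutive blocks, ending a block as soon
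as every member of $\mathcal L$ has occurred in it. The last block may be
incomplete. Without its last step, each block omits a member of
$\mathcal L$. By the induction hypothesis, a block leading from $y$ to $y'$
has length at most $C''(|y|^2-|y'|^2)^{1/2}$. This proves the claim if no
block is complete.

A complete block visits every $L\in\mathcal L$, and therefore
\begin{equation}\label{block}
|y|\le C'C''(|y|^2-|y'|^2)^{1/2}.
\end{equation}
Hence $|y'|\le\gamma|y|$ with a fixed $\gamma<1$, and the total length is
at most $C''|y_0|/(1-\gamma)$. It remains to apply \eqref{block} to the
first block.
\end{proof}

For the last lemma we need two published facts. First, consider a set
defined from equalities and inequalities between real analytic functions on
Euclidean space by Boolean operations and quantifiers, with all variables
ranging over compact boxes. Such a set is subanalytic \cite{DM}. Second, if
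$g$ is subanalytic and $C^1$ near a critical point $\xi_0$, then
$|g-g(\xi_0)|^\gamma\le C|\nabla g|$ near $\xi_0$ for some $\gamma<1$
\cite[Theorem 3.1]{BDL}.

\begin{lem}\label{loj}
The function $g$ in \eqref{defg} satisfies \eqref{lojineq} for some
$p\in[1,2)$. If $k=1$ one may take $p=1$.
\end{lem}

\begin{proof}
Let $k=1$. At each of the two points of $\Sp^0$ we have
$v_\xi=\pi_K((5\xi-f_0)/3)$. Let $F$ be the smallest face containing the
value of $v_0$ at that point. By \eqref{link},
$\nu_0:=2v_0-f_0\in N_F$. Since $P_F=0$ on $F$, we have $\nu_0=-P_Ff_0$.
By hypothesis, $\nu_0$ lies in the relative interior of $N_F$. Hence
$(5\xi_0-f_0)/3=v_0+\nu_0/3$ is an interior point of $F+N_F$, and on this
set $\pi_K$ is linear. So $g$ is a quadratic polynomial near its critical
point $\xi_0$, and \eqref{lojineq} holds with $p=1$.

Let $k=2$, and let $\xi$ range over a small compact box $Q$ centred at
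$\xi_0$. By the second fact above, it suffices to show that $g|_Q$ is
subanalytic.

We regard $v=v_\xi$ as a periodic map on $\R$. It solves \eqref{system} in
dimension one with force $\tilde f=f_0+\eta_\xi-4v$. This force is
uniformly bounded, and hence uniformly Lipschitz by Lemma \ref{basic}. If
$\dist(v(\theta),F)\le\delta$, then
$$|P_F\tilde f(\theta)-P_Ff_0|\le4\delta+C\|\xi-\xi_0\| .$$
So \eqref{ndq} holds with a uniform $\delta$ if $Q$ is small. By Theorem
\ref{measure} with $n=1$, the number of free boundary points of $v$ in one
period is bounded by some $l$ independent of $\xi$.

Thus there are $0=\theta_0\le\dots\le\theta_{l+1}=2\pi$ and faces
$F_0,\dots,F_l$ such that $v$ stays in the relative interior of $F_j$ on
$(\theta_j,\theta_{j+1})$. On this interval $v$ agrees with a solution
$v^j$ on $\R$ of the linear equation
\begin{equation}\label{ode}
(v^j)''+4v^j=({\rm Id}-P_{F_j})(f_0+\eta),
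\end{equation}
where $\eta=\eta_\xi$. The initial data $c_j=(v^j(0),(v^j)'(0))$ are
uniformly bounded. For an empty interval we take $c_j=0$.

Conversely, fix the faces $F_j$. Regard $\xi$, the trigonometric polynomial
$\eta$, the ordered points $\theta_j$ and the data $c_j$ as parameters in a
large compact box. Let $v^j$ solve \eqref{ode} with data $c_j$, and let
$v=v^j$ on $(\theta_j,\theta_{j+1})$. Then $v^j(\theta)$ is analytic in
$\theta$ and the parameters. Also $\Pi v$ and $\mathcal E(v)$, computed
piece by piece, are analytic in the parameters. Consider the following
conditions:
\begin{enumerate}
\item[(a)] consecutive pieces match to first order at the points
$\theta_j$, and so do $v^l$ at $2\pi$ and $v^0$ at $0$;
\item[(b)] $v^j(\theta)\in F_j$ and
$-P_{F_j}(f_0+\eta(\theta))\in N_{F_j}$ for all
$\theta\in(\theta_j,\theta_{j+1})$;
\item[(c)] $\eta=5(\Pi v-\xi)$.
\end{enumerate}
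If they hold, then $v$ satisfies \eqref{link}. Hence $v=v_\xi$ and
$g(\xi)=\mathcal E(v)+\|\eta\|^2/5$. We have seen that for every $\xi\in Q$
they do hold for some parameters and for one of the finitely many choices
of faces. By the first fact above, the graph of $g|_Q$ is subanalytic.
\end{proof}

\end{document}
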